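# Nearly Lossless Black-Box Reductions to Dominant-Strategy Mechanisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. Hartline and B. Lucier (STOC 2010) turned arbitrary allocation algorithms into Bayesian truthful mechanisms with essentially the same expected welfare. E. Gergatsouli, B. Lucier, and C. Tzamos (EC 2019) conjectured that no efficient reduction of this kind exists for dominant strategies, and proved an exponential lower bound for a large class of mechanisms. We give a dominant-strategy reduction for downward-closed environments, covering both single-parameter players and multi-parameter players with explicitly listed valuations of polynomial precision. The mechanism is exactly truthful-in-expectation and keeps a $1-\varepsilon$ fraction of the expected welfare, up to an inverse-polynomial additive term. The price is a quasi-polynomial running time.

## 1 Introduction

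A *mechanism* asks $n\ge2$ selfish players for their valuations, selects an outcome from a set $\mathcal O$, and charges payments. The valuation of player $i$ is a function $v_i:\mathcal O\to[0,1]$ from a known set $\mathcal V_i$, and her *utility* is value minus payment. The valuations are drawn independently from *priors* $\mu_1,\dots,\mu_n$, from which the designer can sample. A mechanism is *truthful-in-expectation* if, whatever the others report, no player gains expected utility by reporting a false element of $\mathcal V_i$. The expectation is over the coins of the mechanism only, so this is dominant-strategy truthfulness for risk-neutral players. The weaker notion of *Bayesian truthfulness* also averages over the valuations of the other players.

Let $\mathcal A$ be any algorithm mapping valuation profiles to outcomes. Write $W_i(\mathcal A)=\mathbb E[v_i(\mathcal A(v))]$, and let $W(\mathcal A)=\sum_iW_i(\mathcal A)$ be the *expected welfare*. A *black-box reduction* must produce a truthful mechanism with expected welfare close to $W(\mathcal A)$. It learns about feasible outcomes by calling $\mathcal A$, which need not have any approximation guarantee.

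We consider *downward-closed* environments. This means that for every outcome $o$ and set $S$ of players we can form an outcome $o|_S$ that has the same value as $o$ for players in $S$ and value zero for the others, whatever their valuations. Combinatorial auctions are an example. Another is the *single-parameter* environment, in which an outcome is a set of served players, subsets of feasible sets are feasible, and $v_i$ is the value of being served.

For Bayesian truthfulness, polynomial-time reductions are known for single-parameter players [12] and for explicitly listed valuations [2, 5, 11]. For dominant strategies, the general approximation-preserving methods need more than an arbitrary algorithm, for instance an integrality-gap verifier [13] or an FPTAS [6]. Chawla, Immorlica, and Lucier [4] ruled out reductions that preserve the worst-case approximation ratio in general environments, and asked whether expected welfare can be preserved. Suksompong [18] gave negative results on preserving welfare pointwise in downward-closed environments.

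Gergatsouli, Lucier, and Tzamos [10] studied the question of [4] for downward-closed single-parameter environments. They showed that, for some constants $c,c'>0$, every *maximal-in-distributional-range* reduction with $e^{n^{c'}}$ calls loses a factor $n^c$. They conjectured that efficient reductions to general dominant-strategy mechanisms do not exist either. *We show that quasi-polynomially many calls suffice to keep a $1-\varepsilon$ fraction of the welfare.*

It helps to recall the Bayesian reduction of [2, 11] for players with $K$ equally likely types.

1. For each player and each pair of types $s,a$, estimate the expected value that type $s$ obtains from $\mathcal A$ by reporting $a$.
2. Compute a maximum-weight perfect matching for these values.
3. Replace every report by its partner in the matching, call $\mathcal A$, and charge the dual prices.

Step 3 is called *ironing*. It preserves the input distribution, so on average the players do not disturb each other. For dominant strategies there are two obstacles. First, the matching has to depend on the other reports. Ironing one player then spoils the others, and repeated ironing leads to a recursion of exponential size. Second, truthfulness must hold exactly at each of exponentially many profiles.

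Our plan resembles that of Elbassioni, Mehlhorn, and Ramezani [9], who implement the Lavi–Swamy mechanism [13] without solving its exponentially large decomposition LP. They use an iterative procedure to assemble a short convex combination of oracle answers that is only approximately right. They then use downward closure to make it exact, so that the error affects welfare but not truthfulness. Our construction has two similar stages. Their iteration, the multiplicative weights method, needs an oracle with a worst-case guarantee, so our first stage has to be different.

### 1.1 Our Results

A call to $\mathcal A$, an evaluation of a valuation, a restriction $o|_S$, a random draw, and an arithmetic operation each count as one step. If $\mathcal A$ is randomized, we supply its random bits.

**Arbitrary Valuations.** The main result assumes nothing about the structure of the valuations.

**Theorem 1.** *Let $\rho\in(0,1)$. Consider a downward-closed environment in which each $\mathcal V_i$ is a list of at most $k$ valuations and all values are multiples of $1/H$. Let $N=nkH$. For every algorithm $\mathcal A$ there is a mechanism, constructed and run in time $N^{O(1+\log N/\log(1/\rho))}$, with the following properties:*

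- *(C1) Payments are nonnegative.*
- *(C2) A truthful player has nonnegative utility with probability one.*
- *(C3) The mechanism is truthful-in-expectation.*
- *(C4) Every player $i$ has expected value at least $\rho\,W_i(\mathcal A)-1/H$.*

Since $H$ can be replaced by any multiple of itself, the additive term can be any inverse polynomial. For $\rho=1-\varepsilon$ the time is $N^{O(\varepsilon^{-1}\log N)}$. For $\rho=N^{-c}$, with any fixed $c>0$, it is polynomial. Some dependence on $k$ is unavoidable, even for Bayesian truthfulness [10].

For example, take a combinatorial auction with submodular valuations as in Theorem 1, and let $\mathcal A$ be Vondrák's algorithm [19]. Using only value queries, we obtain a truthful-in-expectation mechanism with a $1-1/e-\varepsilon$ fraction of the expected optimum, up to the additive term. For unrestricted submodular valuations and no prior, efficient mechanisms of this kind lose a polynomial factor [8].

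**Single-Parameter Players.** In the setting of the conjecture, the priors may be continuous.

**Theorem 2.** *Let $\varepsilon,\gamma\in(0,1/2]$, and let $\mathcal A$ be any algorithm for a downward-closed single-parameter environment.*

*(a) If the values lie in $[0,1]$, there is a mechanism with (C1) to (C3), expected welfare at least $(1-\varepsilon)W(\mathcal A)-\gamma$, and running time $(n/\gamma)^{O(\varepsilon^{-1}\log(n/\gamma))}$.*

*(b) If every player can be served alone and the values are nonnegative with known finite means, there is a mechanism with (C1) to (C3), expected welfare at least $(1-2\varepsilon)W(\mathcal A)$, and running time $(n/\varepsilon)^{O(\varepsilon^{-1}\log(n/\varepsilon))}$.*

Hence the lower bound of [10] does not extend to dominant-strategy mechanisms, and these are strictly more powerful than maximal-in-distributional-range mechanisms in this model. We fall short of polynomial time, however. Theorem 2 does not decide the conjecture of [10] when it is read as a statement about polynomially many calls and constant loss. It shows that no lower bound for constant loss can exceed $n^{O(\log n)}$.

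**Polynomial Time for Packing Problems.** In a *packing problem*, $\mathcal O\subseteq\{0,1\}^{n\times m}$ is closed under decreasing coordinates, and $v_i(x)=\sum_jv_{ij}x_{ij}$ with $v_{ij}\ge0$ and $\sum_jv_{ij}\le1$. Here polynomial time costs only a polylogarithmic factor, and the values need not lie on a grid.

**Theorem 3.** *Consider a packing problem with $|\mathcal V_i|\le k$. Let $\gamma\in(0,1/2]$ and $N=nmk/\gamma$. For every algorithm $\mathcal A$ there is a mechanism with (C1) to (C3) that runs in time polynomial in $N$ and gives every player $i$ expected value at least $\alpha W_i(\mathcal A)-\gamma$, where $\alpha=\Omega(1/\log^2N)$.*

**On the Ingredients.** Ironing by matchings is due to [2, 11, 12]. Resampling each bid with small probability was used in [1] to compute payments. Our estimates come from the low-degree learning method [3, 14]. Serving a single player with small probability and switching off "inactive" players appears in [7, 9], and mixing in a strictly truthful rule to absorb errors appears in [12].

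The new step is Lemma 3. It irons the *noisy* version of an algorithm while modifying only the *noise-free* version. We can therefore iron polynomially many times and pay for the noise once.

## 2 A Nearly Truthful Convex Combination

Until Subsection 3.2 we consider *uniform instances*. Each player has a type drawn uniformly from $[K]=\{1,\dots,K\}$, and type $s$ of player $i$ has valuation $v_{i,s}$. Different types may share a valuation. When $i$ is fixed, we write a profile as $t=(s,z)$, where $z=t_{-i}\in\Omega:=[K]^{n-1}$.

We first review two standard tools (Subsection 2.1). We then iron one player (Subsection 2.2) and all players (Subsection 2.3). In Subsection 2.4 we turn the result into a short convex combination.

### 2.1 Noise and Matchings

A *noisy copy* $z'$ of $z\in\Omega$ keeps each coordinate independently with probability $\rho$ and otherwise redraws it uniformly. Define $Tf(z)=\mathbb E[f(z')]$. The operator $T$ acts entrywise on matrix-valued functions. If $z$ is uniform, then $(z,z')$ and $(z',z)$ have the same distribution.

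**Lemma 1.** *Let $\delta\in(0,1)$, $d=\lceil\log(2/\delta)/\log(1/\rho)\rceil$, and $M=\lceil4(nK)^{2d}/\delta^2\rceil$. Let $f:\Omega\to[0,1]$, and suppose that for any $y$ we can sample a random variable in $[0,1]$ with mean $f(y)$. From $M$ such samples we can construct a function $\tilde f$ with*
$$\mathbb E\,|\tilde f(z)-Tf(z)|\le\delta,$$
*where the expectation is over the samples and an independent uniform $z$. Evaluating $\tilde f$ takes time $O(Mn^2)$ and needs no further samples.*

Appendix I contains the proof. The last sentence of the lemma is what removes the recursion.

For a $K\times K$ matrix $X$, let $\|X\|$ be the largest absolute value of an entry, and let
$$\operatorname{gap}(X)=\max_\pi\frac1K\sum_s\bigl(X[s,\pi(s)]-X[s,s]\bigr),$$
where $\pi$ ranges over the permutations of $[K]$. The gap is nonnegative and positively homogeneous, and
$$|\operatorname{gap}(X)-\operatorname{gap}(X')|\le2\|X-X'\|.\tag{1}$$

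The next lemma combines Rochet's criterion [17] with the payment rule of [13].

**Lemma 2.** *Fix player $i$ and the reports of the others. Let $X[s,a]$ be the expected value of type $s$ for the outcome chosen when $i$ reports $a$. If $\operatorname{gap}(X)=0$, then payments for $i$ satisfying (C1) to (C3) can be computed from $X$ in polynomial time.*

*Proof.* The identity is a maximum-weight perfect matching for $X$. By duality and complementary slackness there are numbers $u(s),p(a)$ with $u(s)+p(a)\ge X[s,a]$, with equality for $a=s$. Thus
$$X[s,s]-p(s)\ge X[s,a]-p(a)\quad\text{for all }s,a.$$
Shift $p$ so that its minimum is zero. Taking $a$ to be a minimizer gives $0\le p(s)\le X[s,s]$.

If the report is $a$ and the outcome is $o$, charge $p(a)v_{i,a}(o)/X[a,a]$, or zero if $X[a,a]=0$. The expected charge is $p(a)$, which gives (C3). The charge lies between $0$ and $v_{i,a}(o)$, which gives (C1) and (C2). ∎

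### 2.2 Ironing One Player

For a randomized algorithm $\mathcal B:[K]^n\to\mathcal O$ and a player $i$, define
$$V_i^{\mathcal B}(z)[s,a]=\mathbb E\bigl[v_{i,s}(\mathcal B(a,z))\bigr],\qquad G_i(\mathcal B)=\mathbb E_z\bigl[\operatorname{gap}(TV_i^{\mathcal B}(z))\bigr].$$
So $G_i(\mathcal B)$ measures how far $\mathcal B$ is from being truthful for $i$ when the other reports pass through noise.

The procedure $\mathrm{Iron}(\mathcal B,i,\delta)$ applies Lemma 1 to each of the $K^2$ entries of $V_i^{\mathcal B}$, obtaining the samples by running $\mathcal B$. This yields a stored function $\tilde V$ with
$$\mathbb E\,\|\tilde V(z)-TV_i^{\mathcal B}(z)\|\le K^2\delta.\tag{2}$$
Let $\pi_z$ be a permutation maximizing $\sum_s\tilde V(z)[s,\pi(s)]$, with ties broken by a fixed rule. The procedure returns the following algorithm $\mathcal B'$:

> On input $(s,z)$, draw a noisy copy $z'$ of $z$ and return $\mathcal B(\pi_{z'}(s),z)$.

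The noisy copy only selects the permutation. The algorithm $\mathcal B$ still receives the original $z$.

**Lemma 3.** *We have $W_j(\mathcal B')=W_j(\mathcal B)$ for all $j\ne i$. In expectation over the stored samples,*
$$\mathbb E\,W_i(\mathcal B')\ge W_i(\mathcal B)+G_i(\mathcal B)-2K^2\delta.$$

*Proof.* Fix the samples and let $(s,z)$ be uniform. Given $z$ and $z'$, the type $\pi_{z'}(s)$ is uniform. Hence $\mathcal B$ receives a uniform profile in which every $j\ne i$ has her true type. This proves the first claim.

Write $V=V_i^{\mathcal B}$. By the symmetry of $(z,z')$ we have $\mathbb E[V(z)\mid z']=TV(z')$. Therefore
$$\begin{aligned}
W_i(\mathcal B')-W_i(\mathcal B)
&=\mathbb E_{z,z'}\,\frac1K\sum_s\bigl(V(z)[s,\pi_{z'}(s)]-V(z)[s,s]\bigr)\\
&=\mathbb E_{z'}\,\frac1K\sum_s\bigl(TV(z')[s,\pi_{z'}(s)]-TV(z')[s,s]\bigr)\\
&\ge\mathbb E_{z'}\bigl[\operatorname{gap}(TV(z'))-2\|\tilde V(z')-TV(z')\|\bigr].
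\end{aligned}$$
The inequality holds because $\pi_{z'}$ is optimal for $\tilde V(z')$, and the average weight of any permutation differs by at most $\|\tilde V(z')-TV(z')\|$ between the two matrices. Since $z'$ is uniform, (2) completes the proof. ∎

### 2.3 Ironing All Players

Ironing player $i$ may increase $G_j$ for another player $j$, but it leaves $W_j$ unchanged. So $W_j$ can serve as a potential.

**Algorithm 1** (input: $\mathcal A$ and $\beta\in(0,1)$)

1. Set $R=\lceil2n/\beta\rceil$, $\delta=\beta/(4RK^2)$, and $\mathcal B_0=\mathcal A$.
2. For $r=0,\dots,R-1$, choose a player $i_r$ uniformly at random and set $\mathcal B_{r+1}=\mathrm{Iron}(\mathcal B_r,i_r,\delta)$.
3. Return $\mathcal B=\mathcal B_r$ for a uniformly random $r\in\{0,\dots,R-1\}$.

**Lemma 4.** *For every player $i$, we have $\mathbb E\,G_i(\mathcal B)\le\beta$ and $\mathbb E\,W_i(\mathcal B)\ge W_i(\mathcal A)-\beta$. Algorithm 1 and each run of $\mathcal B$ take time $P^{O(1+\log P/\log(1/\rho))}$, where $P=nK/\beta$.*

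*Proof.* Player $i$ is chosen with probability $1/n$ in each round. By Lemma 3,
$$\mathbb E\,W_i(\mathcal B_{r+1})-\mathbb E\,W_i(\mathcal B_r)\ge\frac1n\bigl(\mathbb E\,G_i(\mathcal B_r)-2K^2\delta\bigr).\tag{3}$$
The left-hand sides sum to at most $1$. Hence
$$\mathbb E\,G_i(\mathcal B)\le n/R+2K^2\delta\le\beta.$$
Since $G_i\ge0$, inequality (3) also gives $\mathbb E\,W_i(\mathcal B_r)\ge W_i(\mathcal A)-2RK^2\delta\ge W_i(\mathcal A)-\beta$ for every $r$.

A run of $\mathcal B_{r+1}$ evaluates $K^2$ stored functions, computes one matching, and calls $\mathcal B_r$ *once*. So a run of any $\mathcal B_r$ takes time $M\cdot P^{O(1)}$, with $M$ as in Lemma 1. Algorithm 1 performs $RK^2M$ such runs. The time bound follows from $1/\delta=P^{O(1)}$. ∎

### 2.4 A Short Convex Combination

Lemma 2 needs exact expected values, so we replace $\mathcal B$ by a lottery with small support. A *trial* for $\mathcal B$ consists of a set $S$ containing each player independently with probability $\rho$, a uniform profile $y$, and all random choices for one run of $\mathcal B$. It defines the deterministic map
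$$o(t)=\mathcal B(t_S,y_{[n]\setminus S})\big|_S.$$
Thus the players outside $S$ are replaced by dummies and receive nothing.

**Theorem 4.** *Let $\beta\in(0,1)$ and $L=\lceil K^4/\beta^2\rceil$. Within the time bound of Lemma 4 we can construct, and later evaluate, maps $o_1,\dots,o_L:[K]^n\to\mathcal O$ such that the matrices*
$$U_i(z)[s,a]=\frac1L\sum_{l=1}^Lv_{i,s}(o_l(a,z))$$
*satisfy, for every player $i$,*
$$\mathbb E\,\operatorname{gap}(U_i(t_{-i}))\le2\beta\qquad\text{and}\qquad\mathbb E\,U_i(t_{-i})[t_i,t_i]\ge\rho\,W_i(\mathcal A)-\beta.$$
*The expectations are over the construction and a uniform profile $t$.*

*Proof.* Run Algorithm 1 and draw $L$ independent trials for its output $\mathcal B$. Fix $\mathcal B$ and $z$. In a trial, player $i$ lies in $S$ with probability $\rho$. Independently of this, the other inputs of $\mathcal B$ form a noisy copy of $z$. Hence $U_i(z)$ has mean $\rho\,TV_i^{\mathcal B}(z)$. Since $T$ preserves averages over $z$, Lemma 4 gives the second inequality.

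Each entry of $U_i(z)$ has standard deviation at most $1/(2\sqrt L)$, so
$$\mathbb E\,\|U_i(z)-\rho\,TV_i^{\mathcal B}(z)\|\le K^2/(2\sqrt L)\le\beta/2.$$
By (1) and Lemma 4, the expected gap is at most $\rho\beta+\beta\le2\beta$. ∎

## 3 Exactly Truthful-in-Expectation Mechanisms

We now remove the remaining gap. We treat uniform instances first (Subsection 3.1), and then derive Theorem 1 (Subsection 3.2) and Theorem 2 (Subsection 3.3).

### 3.1 Uniform Priors

**Theorem 5.** *Let $q\in(0,1)$, and consider a uniform instance whose values are multiples of $1/H$. Algorithm 2 below satisfies (C1) to (C3) and gives every player $i$ expected value at least $\rho W_i(\mathcal A)-3q$. It takes time $P^{O(1+\log P/\log(1/\rho))}$, where $P=nKH/q$.*

Set
$$\lambda=\frac{q}{2nHK^3},\qquad\beta=\frac{q\lambda}{2},$$
and take the maps $o_l$ from Theorem 4. Call player $i$ *active* at $z$ if $\operatorname{gap}(U_i(z))\le\lambda$. This condition does not involve her own report.

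Fix $i$ and $z$, and list the $KL$ outcomes $o_l(a,z)$ in a fixed order. Write $s\sim s'$ if $v_{i,s}$ and $v_{i,s'}$ agree on all listed outcomes. For a pair $(b,c)\in[K]^2$, let $o_{bc}$ be the first listed outcome $o$ with $v_{i,b}(o)>v_{i,c}(o)$, if there is one. In that case let $\theta_{bc}=v_{i,b}(o_{bc})-1/(2H)$.

The *solo lottery* for report $a$ chooses $(b,c)$ uniformly. If $o_{bc}$ exists and $v_{i,a}(o_{bc})>\theta_{bc}$, it returns $o_{bc}|_{\{i\}}$. Otherwise it serves nobody. Let $Z_i(z)[s,a]$ be the expected value of type $s$ for this lottery.

**Lemma 5.** *If $i$ is active at $z$, then $X=(1-q)U_i(z)+\frac qnZ_i(z)$ has gap zero.*

*Proof.* Write $U=U_i(z)$ and $Z=Z_i(z)$. View the solo lottery as offering $o_{bc}$ at price $\theta_{bc}$, and let $\theta(a)$ be the expected price paid under report $a$. A truthful report makes the best decision on every offer.

Suppose $s\not\sim a$. Then $o_{sa}$ or $o_{as}$ exists. Recall that distinct values differ by at least $1/H$. If $o_{sa}$ exists, report $a$ declines an offer on which type $s$ gains $1/(2H)$. If $o_{as}$ exists, report $a$ accepts an offer on which type $s$ loses at least $1/(2H)$. Hence, for all $s$ and $a$,
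$$Z[s,a]-\theta(a)\le Z[s,s]-\theta(s)-\frac{\mathbf 1[s\not\sim a]}{2HK^2}.\tag{4}$$
Let $\pi$ be a permutation.

*Case 1:* $s\sim\pi(s)$ for all $s$. Then rows $s$ and $\pi(s)$ of $X$ coincide, so
$$\sum_sX[s,\pi(s)]=\sum_sX[\pi(s),\pi(s)]=\sum_sX[s,s].$$

*Case 2:* $s\not\sim\pi(s)$ for some $s$. Sum (4) over all $s$ with $a=\pi(s)$. The prices cancel, and we obtain
$$\sum_s\bigl(X[s,\pi(s)]-X[s,s]\bigr)\le K\operatorname{gap}(U)-\frac{q}{2nHK^2}\le0.$$
In both cases $\pi$ is no better than the identity. ∎

**Algorithm 2** (input: the reported profile $t$)

1. Construct $o_1,\dots,o_L$ without looking at $t$.
2. Compute $U_i(t_{-i})$ and $Z_i(t_{-i})$ for all $i$. Let $I$ be the set of active players.
3. With probability $1-q$, return $o_l(t)|_I$ for a uniform $l$.
4. Otherwise choose a uniform player $i$. Run her solo lottery if $i\in I$, and serve nobody if $i\notin I$.
5. Charge active players according to Lemma 2, using the matrix of Lemma 5. Inactive players pay nothing.

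*Proof of Theorem 5.* Fix the result of Step 1, a player $i$, and any reports $z$ of the others. If $i$ is inactive at $z$, her value and payment are zero for every report.

Suppose she is active. Her report may change which other players are active, but removing them does not change her value. Her matrix of expected values is therefore exactly the matrix $X$ of Lemma 5. Lemmas 2 and 5 give (C1) to (C3).

By Theorem 4 and Markov's inequality, $i$ is inactive with probability at most $2\beta/\lambda=q$. Step 4 is executed with probability $q$. As values lie in $[0,1]$, her expected value is at least
$$\mathbb E\,U_i(t_{-i})[t_i,t_i]-2q\ge\rho W_i(\mathcal A)-\beta-2q\ge\rho W_i(\mathcal A)-3q.$$
Step 2 evaluates each $o_l$ on at most $nK$ profiles, so the time bound follows from Theorem 4. ∎

### 3.2 Arbitrary Priors

**Lemma 6.** *Let $|\mathcal V_i|\le k$, let $1/q$ be an integer, and let $K=k+k(n/q)^2$ and $\alpha\in(0,1]$. Suppose we have a reduction for uniform instances with $K$ types and valuations from the $\mathcal V_i$ that satisfies (C1) to (C3) and gives each player $i$ expected value at least $\alpha W_i(\mathcal A)-3q$. Then we have one for arbitrary independent priors with the bound $\alpha W_i(\mathcal A)-5q$.*

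*Proof.* For each player form a list $v_{i,1},\dots,v_{i,K}$. The first $K-k$ entries are independent samples from $\mu_i$, and the last $k$ entries include every element of $\mathcal V_i$. Let
$$\mathcal A'(t)=\mathcal A(v_{1,t_1},\dots,v_{n,t_n}).$$
For each $v\in\mathcal V_i$, draw a uniform position $\sigma_i(v)$ among those holding $v$. On reports $v_1,\dots,v_n$, run the mechanism for $\mathcal A'$ on the types $\sigma_i(v_i)$. Since type $\sigma_i(v)$ has valuation $v$, properties (C1) to (C3) carry over.

A uniform profile $t$ uses only sampled entries with probability at least $1-nk/K\ge1-q$. In that case, averaged over the lists, the input of $\mathcal A$ has distribution $\prod_i\mu_i$. So $\mathbb E\,W_i(\mathcal A')\ge W_i(\mathcal A)-q$.

Let $\nu_i$ be the distribution of a uniform entry of the $i$-th list. Given the lists, the total variation distance of $\sigma_i(v_i)$ from the uniform distribution equals that between $\mu_i$ and $\nu_i$. Its expectation is at most
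$$\frac12\sum_{v\in\mathcal V_i}\sqrt{\frac{\mu_i(v)}{K-k}}+\frac kK\le\frac12\sqrt{\frac k{K-k}}+\frac{q^2}{n^2}\le\frac qn.$$
The profile of types is thus at expected distance at most $q$ from uniform, which costs each player at most $q$. The total additive loss is at most $5q$. ∎

*Proof of Theorem 1.* Combine Theorem 5 and Lemma 6 with $\alpha=\rho$ and $q=1/(5H)$. Then $nKH/q=N^{O(1)}$. ∎

### 3.3 Single-Parameter Players

*Proof of Theorem 2.* (a) Let $H=\lceil2n/\gamma\rceil$, $k=H+1$, $q=1/(5H)$, and $\rho=1-\varepsilon$. Round all bids down to multiples of $1/H$. We use Theorem 5 and the construction of Lemma 6 with one change: the lists store unrounded samples, and $\mathcal A'$ passes these to $\mathcal A$. The valuation of a position is its rounded entry, and $\sigma_i$ and $\nu_i$ refer to rounded entries.

Rounding lowers $W_i(\mathcal A')$ by at most $1/H$, and the other estimates are unchanged. Every player therefore has expected value at least $(1-\varepsilon)W_i(\mathcal A)-2/H$. Summing gives the welfare bound.

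It remains to define payments for bids off the grid. Fix the lists, the $\sigma_j$, the maps $o_l$, and the other bids. Let $x(b)$ be the probability that $i$ is served with bid $b$. For grid points $b<b'$, adding the two truthfulness inequalities gives $(b'-b)(x(b')-x(b))\ge0$. So $x$ is a nondecreasing step function, and it can be computed exactly. Myerson's expected payment [16],
$$p(b)=b\,x(b)-\int_0^bx(u)\,du,$$
makes it truthful. Charging $p(b)/x(b)\in[0,b]$ upon service, and nothing otherwise, gives (C1) to (C3).

(b) Scale the values so that the largest mean is $1$, and let $\Lambda=4n^2/\varepsilon$. Let $w$ be the welfare of $\mathcal A$ on the random profile $v$, and let $E$ be the event that no value exceeds $\Lambda$. By independence and Markov's inequality,
$$D:=\sum_i\mathbb E\bigl[v_i\,\mathbf 1[v_j>\Lambda\text{ for some }j\ne i]\bigr]\le n^2/\Lambda=\varepsilon/4.$$

Apply (a) to the truncated values $v_i\mathbf 1[v_i\le\Lambda]$, measured in units of $\Lambda$, with $\gamma=\varepsilon/(4\Lambda)$. On the truncated values, the resulting mechanism has expected welfare at least $(1-\varepsilon)\mathbb E[w\mathbf 1_E]-\varepsilon/4$. At most $D$ of this arises outside $E$.

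Run this mechanism if no bid exceeds $\Lambda$. Otherwise serve only the highest bidder, breaking ties by index. This rule is monotone, so payments can be defined as in (a). Outside $E$, the players other than the highest bidder contribute at most $D$ to $\mathbb E[w]$. The expected welfare is thus at least
$$(1-\varepsilon)W(\mathcal A)-\varepsilon/4-2D\ge(1-\varepsilon)W(\mathcal A)-\varepsilon.$$

Finally, with probability $\varepsilon$, ignore the bids and serve a player of mean $1$ for free. This gains $\varepsilon$, and the total is at least $(1-\varepsilon)^2W(\mathcal A)\ge(1-2\varepsilon)W(\mathcal A)$. ∎

## 4 A Polynomial-Time Reduction for Packing Problems

For packing problems we can follow the scheme of [9]. We take a truthful fractional allocation, dominate a scaled copy of it by a convex combination of feasible points, and remove the excess. The fractional allocation comes from the Bayesian reduction, and the dominating combination comes from trials with small $\rho$.

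We use the reverse hypercontractive inequality of Mossel, Oleszkiewicz, and Sen [15]. Write $\|f\|_p=(\mathbb Ef^p)^{1/p}$. For positive $f$ and nonzero $r<p<1$,
$$\|Tf\|_r\ge\|f\|_p\qquad\text{whenever}\qquad\rho\le\frac{1-p}{1-r}.\tag{5}$$
By continuity, this also holds for nonnegative $f$ with positive mean.

**Lemma 7.** *Let $\ell\ge1$ and $\rho=1/(\ell+1)^2$. If $f:\Omega\to[0,1]$ has mean $\phi\ge e^{-\ell}$, then $\Pr_z[Tf(z)<\phi/e^2]\le e^{-\ell}$.*

*Proof.* Take $p=\ell/(\ell+1)$ and $r=-\ell$. Since $f^p\ge f$, we have $\|f\|_p\ge\phi^{1+1/\ell}\ge\phi/e$. By (5), $\mathbb E[(Tf)^{-\ell}]\le(\phi/e)^{-\ell}$. Now apply Markov's inequality. ∎

*Proof of Theorem 3.* Let $q=1/\lceil5/\gamma\rceil$. By Lemma 6 it suffices to achieve $\alpha W_i(\mathcal A)-3q$ on uniform instances with $K=N^{O(1)}$ types.

*The fractional allocation.* Let $\phi_{ij}(a)$ be the probability that coordinate $(i,j)$ of $\mathcal A(a,z)$ is one, for uniform $z$. With polynomially many calls we estimate all these numbers within $q/3$, except with probability $q$. Subtract $2q/3$ from each estimate and truncate at zero to obtain $y_{ij}(a)$. If the estimation succeeds, then
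$$\phi_{ij}(a)-q\le y_{ij}(a)\le\phi_{ij}(a),\qquad\text{and}\qquad y_{ij}(a)>0\ \Rightarrow\ \phi_{ij}(a)\ge q/3.\tag{6}$$

Let the permutation $\pi_i$ maximize $\sum_sv_{i,s}\cdot y_i(\pi_i(s))$, and set $x_i^*(s)=y_i(\pi_i(s))$. The matrix $(v_{i,s}\cdot x_i^*(a))_{s,a}$ has gap zero. Under (6), comparing $\pi_i$ with the identity shows that its average diagonal entry is at least $W_i(\mathcal A)-q$.

*The dominating combination.* Set
$$\ell=\lceil\ln(3mK/q)\rceil,\qquad\rho=\frac1{(\ell+1)^2},\qquad\alpha=\frac\rho{15},\qquad L=\Bigl\lceil\frac{12e^{\ell+2}}{\rho q}\Bigr\rceil.$$
Draw $L$ trials for $\mathcal B(t)=\mathcal A(\pi_1(t_1),\dots,\pi_n(t_n))$, and let $\bar x(t)=\frac1L\sum_lo_l(t)$. Now call $i$ active at $z$ if $\bar x_i(a,z)\ge\alpha x_i^*(a)$ for all $a\in[K]$.

Assume (6), and fix $a,j$ with $x^*_{ij}(a)>0$. The function $f(z)=\Pr[\mathcal B(a,z)_{ij}=1]$ has mean $\phi=\phi_{ij}(\pi_i(a))\ge q/3\ge e^{-\ell}$. The number $\bar x_{ij}(a,z)$ is an average of $L$ independent Bernoulli variables with mean $\tau=\rho\,Tf(z)$.

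By Lemma 7, $\tau\ge\rho\phi/e^2$ except with probability $e^{-\ell}$ over $z$. For such $z$, Chebyshev's inequality gives
$$\bar x_{ij}(a,z)\ge\tau/2\ge\alpha x^*_{ij}(a)$$
except with probability $4/(L\tau)\le e^{-\ell}$. So $i$ is inactive with probability at most $2mKe^{-\ell}\le q$.

*The exact decomposition.* On reports $t$, the target point gives $\alpha x_i^*(t_i)$ to each active player and zero to the others. It is dominated by $\bar x(t)$, so it has an exact convex decomposition [9, Theorem 5]. For 0-1 vectors this is simple to sample: choose $o_l(t)$ for a uniform $l$, and keep each nonzero coordinate $(i,j)$ with probability equal to its target divided by $\bar x_{ij}(t)$.

Whether a player is active does not depend on her report. Her matrix of expected values therefore has gap zero, whether or not the estimation succeeded, and Lemma 2 gives (C1) to (C3). Her expected value is at least $\alpha(W_i(\mathcal A)-q)-2q\ge\alpha W_i(\mathcal A)-3q$. All steps take polynomial time, and $\alpha=\Omega(1/\log^2N)$. ∎

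## Appendix I: Low-Degree Estimates of Noisy Functions

*Proof of Lemma 1.* Let $\chi(a,b)=K\cdot\mathbf 1[a=b]-1$. Relative to the uniform distribution, a noisy copy of $z$ has density $\prod_j(1+\rho\chi(z_j,y_j))$ at $y$. Expanding the product gives
$$Tf=\sum_S\rho^{|S|}f_S,\qquad f_S(z)=\mathbb E_y\Bigl[f(y)\prod_{j\in S}\chi(z_j,y_j)\Bigr],$$
where $S$ ranges over the sets of coordinates. The case $\rho=1$ shows that $f=\sum_Sf_S$.

The function $f_S$ depends only on the coordinates in $S$ and averages to zero over each of them. Hence the $f_S$ are pairwise orthogonal, and $\sum_S\mathbb Ef_S^2=\mathbb Ef^2\le1$. The truncation $g=\sum_{|S|\le d}\rho^{|S|}f_S$ therefore satisfies
$$\mathbb E_z\bigl(g(z)-Tf(z)\bigr)^2\le\rho^{2d}\le\delta^2/4.$$

Define
$$\Gamma(z,y)=\sum_{|S|\le d}\rho^{|S|}\prod_{j\in S}\chi(z_j,y_j).$$
The sum has at most $n^d$ terms, each of absolute value at most $K^d$, so $|\Gamma|\le(nK)^d$. It equals the sum of the coefficients of $\xi^0,\dots,\xi^d$ in $\prod_j(1+\xi\rho\chi(z_j,y_j))$, and can thus be computed in time $O(n^2)$.

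Draw independent uniform points $y^1,\dots,y^M$ and, for each, an independent sample $F^h\in[0,1]$ with mean $f(y^h)$. Store these and set
$$\tilde f(z)=\frac1M\sum_{h=1}^MF^h\,\Gamma(z,y^h).$$
For each $z$, this has mean $g(z)$ and variance at most $(nK)^{2d}/M\le\delta^2/4$. By the triangle inequality and Cauchy–Schwarz,
$$\mathbb E\,|\tilde f(z)-Tf(z)|\le\delta/2+\delta/2=\delta.$$
This proves the lemma. ∎
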